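\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ngo}{\mathfrak{n}}
\newcommand{\pca}{\mathcal{P}}
\newcommand{\eca}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\unm}{\tfrac12}
\newcommand{\unc}{\tfrac14}
\newcommand{\hg}{\hat g}
\newcommand{\bg}{\bar g}
\newcommand{\tg}{\tilde g}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}

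\title[The Ricci flow on filtered manifolds]{On the initial value problem for the Ricci flow on filtered manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Ricci flows on a closed manifold, of any dimension, which degenerate as $t\to0$ at different power rates along a flag of distributions. Such a flow exists if and only if the flag is compatible with the Lie bracket and its symbol algebras carry a smooth field of nilsoliton metrics with the corresponding derivation. This field can be prescribed freely and it determines the flow. No symmetry is assumed, and the isomorphism class of the symbol may vary from point to point. As applications, contact metric manifolds, quaternionic contact manifolds and rank two sub-Riemannian structures with nowhere vanishing Levi form are backward limits of rescaled Ricci flows, and every closed almost contact manifold carries a Ricci flow coming out of a point.
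\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Cao and Saloff-Coste \cite{CS} discovered that the Ricci flow of a locally homogeneous $3$-manifold, when run backward, typically becomes singular in finite time and converges after rescaling to a sub-Riemannian geometry (see also \cite{CGS}, and \cite{Bll} for dimension $4$). These results are obtained by writing the metric in diagonal form and studying a small system of ODEs. Such a reduction is seldom available, even on nilpotent Lie groups: Lauret and Will \cite{LW} proved that the bases in which all diagonal metrics have diagonal Ricci tensor are precisely the nice ones, and many Lie algebras have none.

There is however a class of solutions which are always diagonal \cite[Section 5]{LW}. The Ricci tensor of an inner product on a nilpotent Lie algebra $\ngo$ is given, in terms of an orthonormal basis, by
\begin{equation}\label{ricci}
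\Rc(X,X)=-\unm\sum\la[X,X_i],X_j\ra^2+\unc\sum\la[X_i,X_j],X\ra^2.
\end{equation}
An inner product $\gamma$ is a {\it nilsoliton} \cite{L1} if, up to scaling, its Ricci operator is
\begin{equation}\label{sol}
\Ric_\gamma=\unm(W-I)
\end{equation}
for a derivation $W$, which is then positive definite \cite{Hbr}. The corresponding Ricci flow is $g(t)=t\,\gamma(t^{-W}\cdot,\cdot)$, $t>0$. As $t\to0$, some directions shrink to zero and others become infinitely long.

Nilsolitons are best known as models for the flow at large times (see \cite{Pyn,L3}). One may ask whether they also govern the way a Ricci flow can begin on a manifold without any symmetry, and whether the degenerate structure seen at $t=0$ can be used as initial data. The known constructions of flows out of singular spaces, such as \cite{ST,GS}, start from limits of manifolds with a lower curvature bound or from conical singularities, and do not apply to sub-Riemannian spaces. A different flow has been run from the Heisenberg group in \cite{EJ}.

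Let $M$ be a closed connected $n$-manifold. A {\it weighted filtration} $F$ consists of smooth subbundles and real numbers
$$
0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=TM,\qquad 0<a_1<\dots<a_r .
$$
Let $\ngo=\bigoplus F_p/F_{p-1}$, and let $W$ be the endomorphism of $\ngo$ which multiplies $F_p/F_{p-1}$ by $a_p$. We write $F^w$ for the sum of the $F_p$ with $a_p\le w$, and say that $F$ is a {\it Lie filtration} if $[F^u,F^v]\subset F^{u+v}$ for all $u,v$, at the level of sections. In that case the bracket of vector fields induces on each fibre $\ngo_x$ a nilpotent Lie bracket $\mu_x$, the {\it symbol} at $x$, and $W$ is a derivation of it. A {\it nilsoliton datum} is a Lie filtration together with a smooth bundle metric $\gamma$ on $\ngo$ such that \eqref{sol} holds on every $(\ngo_x,\mu_x)$.

Choose complements to identify $TM$ with $\ngo$. Given metrics $g(t)$, $t\in(0,T]$, set
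\begin{equation}\label{hat}
\hg(t):=t^{-1}g(t)\big(t^{W/2}\cdot,t^{W/2}\cdot\big).
\end{equation}
We say that $g(t)$ is {\it adapted} to $F$ if $\hg(t)$ and $\hg(t)^{-1}$ remain bounded in $C^k(M)$ as $t\to0$, for every $k$. Vectors in $F_p\smallsetminus F_{p-1}$ then have squared length of order $t^{1-a_p}$. Changing the complements replaces $\hg(t)$ by its pullback under bundle maps which tend smoothly to the identity. So neither this notion nor the limit of $\hg(t)$ depends on the choice.

\begin{theorem}\label{main}
Let $F$ be a weighted filtration on a closed manifold $M$.
\begin{enumerate}
\item[(i)] If a Ricci flow is adapted to $F$, then $F$ is a Lie filtration, $\hg(t)$ converges in $C^\infty$ to a metric $\gamma$ as $t\to0$, and $(F,\gamma)$ is a nilsoliton datum.
\item[(ii)] For every nilsoliton datum $(F,\gamma)$ there is a Ricci flow $g(t)$, $t\in(0,T]$, such that $\hg(t)\to\gamma$ in $C^\infty$. For some integer $\ell\geq1$, the tensor $\hg$ is smooth in $(t^{1/\ell},x)$ up to $t=0$.
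\item[(iii)] Two Ricci flows adapted to $F$ with the same limit $\gamma$ coincide wherever both are defined.
\end{enumerate}
\end{theorem}

Adapted Ricci flows are therefore in one-to-one correspondence with nilsoliton data. The abelian case $r=1$, $a_1=1$ is the usual initial value problem for a Riemannian metric. Note that part (i) assumes neither a limit nor any relation between the filtration and the weights.

The proof relies on the identification of the Ricci operator with a moment map, which is also the main tool in \cite{LW}. To leading order, the flow of $\hg$ is an ODE at each point of $M$, in general not a diagonal one. Convexity of the moment map makes this ODE distance non-increasing. This single fact yields convergence in (i), the absence of resonances in a formal power series solution, and the agreement of any two solutions to infinite order. No stability of nilsolitons under inhomogeneous perturbations is needed. The plan of solving formally and then correcting is familiar from Einstein metrics with prescribed asymptotics \cite{FG,Bqr}. For the correction and for uniqueness we use the methods of DeTurck \cite{DT}, Shi \cite{Shi} and Kotschwar \cite{Kts}.

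We now turn to sub-Riemannian manifolds $(M,D,\gamma_1)$, where $D\neq TM$ is a bracket generating distribution with a metric $\gamma_1$. The step two structures called {\it balanced} in Section \ref{exist} include all contact metric and quaternionic contact structures.

\begin{theorem}\label{subR}
Let $(M,D,\gamma_1)$ be a closed sub-Riemannian manifold with Carnot--Carath\'eodory distance $d_{cc}$. Assume one of the following:
\begin{enumerate}
\item[(a)] $D$ has step two, rank $p$ and corank $q$, and $\gamma_1$ is balanced. Set $a=\frac{p+2q}{p+4q}$.
\item[(b)] $D$ has rank two and $D+[D,D]$ has rank three everywhere. Set $a=\frac23$.
\end{enumerate}
Then there is a Ricci flow $g(t)$, $t\in(0,T]$, with $|\Rm|\le C/t$ and $\inj\geq c\sqrt t$, such that the distance functions of $t^{a-1}g(t)$ converge uniformly to $d_{cc}$ as $t\to0$.
\end{theorem}

In dimension at least $4$, two further phenomena appear. In (a), the balancing condition is necessary for a flow adapted to $D\subset TM$. In (b), an infinite-dimensional family of flows has the same limit $d_{cc}$, so the sub-Riemannian structure alone is not enough initial data (see Remark \ref{rem}).

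All our classification and uniqueness statements concern adapted flows. We do not classify arbitrary Ricci flows with $|\Rm|\le C/t$.

\section{On the existence of nilsoliton data}\label{exist}

Suppose first that $D$ has rank $p$ and corank $q\geq1$, that $D+[D,D]=TM$, and that $\gamma_1$ is a metric on $D$. Each $\zeta\in(TM/D)^*$ defines a skew-symmetric map $J_\zeta$ of $D$ by
$$
\gamma_1(J_\zeta X,Y)=\zeta([X,Y]),
$$
and $(\zeta,\zeta'):=-\tr J_\zeta J_{\zeta'}$ is an inner product. We call $\gamma_1$ {\it balanced} if at each point $\sum_\alpha J_{\zeta_\alpha}^2$ is a multiple of the identity, where $\{\zeta_\alpha\}$ is an orthonormal basis. Taking traces, the multiple is $-q/p$.

\begin{proposition}\label{two}
The metric $\gamma_1$ extends to a nilsoliton datum on the filtration $D\subset TM$, for some weights, if and only if it is balanced. The extension is then unique, and the weights are $a$ and $2a$, where $a=\frac{p+2q}{p+4q}$.
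\end{proposition}

\begin{proof}
If $a_2>2a_1$ the filtration is not Lie. If $a_2<2a_1$ the symbol is abelian, and \eqref{sol} would give $W=I$. Hence the weights are $a,2a$ for some $a$.

By \eqref{sol} the two summands of $\ngo$ must be orthogonal, and then \eqref{ricci} shows that $\Ric$ preserves them. Put $\beta=a-\frac12$. By \eqref{ricci}, the equation $\Ric=\beta I$ on $TM/D$ says that $\beta>0$ and that the dual metric is $(\cdot,\cdot)/4\beta$. With this metric, $\Ric|_D=2\beta\sum J_{\zeta_\alpha}^2$. This equals $\frac{a-1}{2}I$ if and only if $\gamma_1$ is balanced and $p(1-a)=2q(2a-1)$.
\end{proof}

A metric on a contact distribution $D=\ker\theta$ is balanced if and only if it has the form $d\theta(\cdot,J\cdot)$ for a complex structure $J$ on $D$ and a suitable local contact form $\theta$. Such metrics always exist. Quaternionic contact metrics are balanced, since the $J_{\zeta_\alpha}$ are multiples of complex structures. So is every metric on a free step two distribution, that is, when $q=\binom p2$.

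\begin{example}\label{rank2}
Let $D$ have rank two, with $D+[D,D]$ of rank three everywhere. Choose a hyperplane field $E\supset D$ transverse to $D+[D,D]$. For instance, add to $D$ any complement of $D+[D,D]$. Give $D\subset E\subset TM$ the weights $\frac23,1,\frac43$, omitting $E$ if $n=3$. This is a Lie filtration because any two weights add up to at least $\frac43$. Its symbol is the sum of the $3$-dimensional Heisenberg algebra and $\RR^{n-3}$.

Take arbitrary metrics on $D$ and $E/D$, and define the metric on $TM/E$ by $|[X_1,X_2]|^2=\frac13$ for orthonormal $X_1,X_2\in D$. The Ricci eigenvalues on the three summands are $-\frac16,0,\frac16$, so this is a nilsoliton datum.
\end{example}

\begin{example}\label{235}
Let $D$ have growth vector $(2,3,5)$, and give its derived flag the weights $\frac5{12},\frac{10}{12},\frac{15}{12}$. Any metric on $D$ extends to the symbol by declaring orthonormal the basis defined by
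$$
[X_1,X_2]=\tfrac1{\sqrt3}X_3,\qquad [X_1,X_3]=\unm X_4,\qquad [X_2,X_3]=\unm X_5,
$$
where $X_1,X_2\in D$ are orthonormal. Formula \eqref{ricci} gives $2\Ric=\frac1{12}\operatorname{diag}(-7,-7,-2,3,3)$, which is $W-I$.
\end{example}

\begin{example}\label{nil}
Let $(N,\gamma)$ be a nilsoliton admitting a lattice $\Gamma$. The eigenspaces of $W$ define a left-invariant Lie filtration, which descends to $\Gamma\backslash N$. For any smooth function $f$ on $\Gamma\backslash N$, the map $e^{fW}$ is an automorphism of each symbol and commutes with $W$. Hence $\gamma(e^{fW}\cdot,e^{fW}\cdot)$ is again a nilsoliton datum. This applies in particular to the $6$-dimensional algebra of \cite[Proposition 2.1]{LW}, which admits a nilsoliton but no nice basis.
\end{example}

On the other hand, by Theorem \ref{main}(i), a single point whose symbol admits no nilsoliton rules out every adapted Ricci flow.

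\section{Technical preliminaries}\label{prelim}

In this section $(\ngo,\mu)$ is a fixed nilpotent Lie algebra, and $W$ is a derivation which is diagonalizable over $\RR$. The group $\mathrm{GL}(\ngo)$ acts on brackets by $B\cdot\mu=B\mu(B^{-1}\cdot,B^{-1}\cdot)$, with derivative
$$
\pi(A)\mu=A\mu(\cdot,\cdot)-\mu(A\cdot,\cdot)-\mu(\cdot,A\cdot).
$$
An inner product on $\ngo$ induces one on brackets, with $|\mu|^2=\sum_{i,j}|\mu(X_i,X_j)|^2$, for which $\pi(A)^t=\pi(A^t)$. Formula \eqref{ricci} is equivalent to the moment map identity (see \cite{L2})
\begin{equation}\label{mm}
\tr(\Ric A)=\unc\la\pi(A)\mu,\mu\ra,\qquad A\in\mathfrak{gl}(\ngo).
\end{equation}
In particular, $\Ric$ is orthogonal to all derivations. Moreover,
\begin{equation}\label{comm}
\text{if $A$ and $A^t$ are derivations, then $[A,\Ric]=0$,}
\end{equation}
because $4\tr(\Ric[A,B])=\la\pi(B)\mu,\pi(A^t)\mu\ra=0$ for all $B$.

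Let $\pca$ be the space of inner products on $\ngo$. It is a Hadamard manifold, with distance given by $d(h_1,h_2)^2=\tr A^2$ when $h_2=h_1(e^A\cdot,\cdot)$ and $A$ is symmetric for $h_1$. We consider the vector field on $\pca$ defined by
\begin{equation}\label{N}
\begin{split}
N(h)&:=\unm\big(h(W\cdot,\cdot)+h(\cdot,W\cdot)\big)-h-2\Rc(h,\mu),\\
h^{-1}N(h)&=\unm(W+W^t)-I-2\Ric_h,
\end{split}
\end{equation}
where the transpose is taken with respect to $h$. The first lemma combines known arguments from \cite{Jbl} and \cite{Hbr}.

\begin{lemma}\label{zeros}
We have $N(h)=0$ if and only if $\Ric_h=\unm(W-I)$. In that case the eigenvalues of $W$ are rational.
\end{lemma}

\begin{proof}
If $\Ric_h=\unm(W-I)$, then $W$ is symmetric and $N(h)=0$. Conversely, let $N(h)=0$. Then $\Ric_h$ is a linear combination of $I$ and $W+W^t$, so
$$
|\pi(W^t)\mu|^2=\la\pi([W,W^t])\mu,\mu\ra=4\tr(\Ric_h[W,W^t])=0.
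$$
By \eqref{comm}, $W$ commutes with $\Ric_h$, and hence with $W^t$. A normal operator with real eigenvalues is symmetric, so $\Ric_h=\unm(W-I)$.

In an orthonormal eigenbasis of $W$, the diagonal derivations form a subspace of $\RR^n$ defined by equations with integer coefficients. It contains $W$ and is orthogonal to $W-I$. Thus $W$ is the orthogonal projection of $(1,\dots,1)$ onto a rational subspace.
\end{proof}

\begin{lemma}\label{linear}
Let $N(\gamma)=0$, and identify $T_\gamma\pca$ with the symmetric operators. The linearization $L$ of $N$ at $\gamma$ satisfies
$$
\tr\big((LA)B\big)=-\unm\la\pi(A)\mu,\pi(B)\mu\ra .
$$
In particular, $L$ is symmetric and nonpositive.
\end{lemma}

\begin{proof}
Let $h=\gamma(e^A\cdot,\cdot)$. The map $e^{A/2}$ is an isometric isomorphism from $(\mu,h)$ to $(e^{A/2}\cdot\mu,\gamma)$. Hence, to first order in $A$,
$$
\unm(W+W^t)=W+\unm[W,A],\qquad 2\Ric_h=2\Ric_\gamma+[\Ric_\gamma,A]+\delta,
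$$
where $\delta$ is the derivative at $\tau=0$ of the Ricci operator of $(e^{\tau A}\cdot\mu,\gamma)$. Since $[\Ric_\gamma,A]=\unm[W,A]$, we get $LA=-\delta$. Differentiating \eqref{mm} gives $\tr(\delta B)=\unm\la\pi(A)\mu,\pi(B)\mu\ra$.
\end{proof}

The next lemma is a form of the convexity of Kempf--Ness functions, which was brought into this subject by Heber \cite{Hbr}.

\begin{lemma}\label{contract}
Let $h_i(s)$, $i=1,2$, be curves in $\pca$ with $h_i'=N(h_i)+f_i$, and put $d(s)=d(h_1(s),h_2(s))$. For $s_1<s_2$,
$$
d(s_2)\le d(s_1)+\int_{s_1}^{s_2}\big|h_2^{-1}f_2-h_1^{-1}f_1\big|_{h_1}\,ds .
$$
If $f_1=f_2=0$ and $d$ is constant, then $A=\log(h_1^{-1}h_2)$ is a derivation.
\end{lemma}

\begin{proof}
We have $\unm(d^2)'=\tr(Ah_2^{-1}h_2')-\tr(Ah_1^{-1}h_1')$. The operator $A$ is symmetric for both inner products. So the terms $\unm(W+W^t)-I$ in \eqref{N} contribute $\tr A(W-I)$ to each trace, and they cancel.

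Using $h_1$ for all norms, define
$$
\varphi(\tau)=\unc\la\pi(A)\mu_\tau,\mu_\tau\ra,\qquad \mu_\tau=e^{\tau A/2}\cdot\mu .
$$
By \eqref{mm}, $\tr(A\Ric_{h_1})=\varphi(0)$ and $\tr(A\Ric_{h_2})=\varphi(1)$. Since $\varphi'=\unc|\pi(A)\mu_\tau|^2$, we obtain
$$
\unm(d^2)'=-\unm\int_0^1|\pi(A)\mu_\tau|^2\,d\tau+\tr A\big(h_2^{-1}f_2-h_1^{-1}f_1\big).
$$
Both assertions follow.
\end{proof}

\begin{lemma}\label{back}
Let $h(s)$, $s\le s_0$, stay in a compact subset of $\pca$ and satisfy $h'=N(h)+O(e^{\epsilon s})$ for some $\epsilon>0$. Then $h(s)$ converges to a zero of $N$ as $s\to-\infty$.
\end{lemma}

\begin{proof}
The set $\Omega$ of limit points of $h(s)$ as $s\to-\infty$ is compact and nonempty. If $s_j\to-\infty$, the curves $h(s_j+\cdot)$ subconverge to an entire integral curve of $N$ contained in $\Omega$. So the flow $\phi_s$ of $N$ is defined on $\Omega$ for all $s$, and $\phi_s(\Omega)=\Omega$.

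Let $c$ be the circumcenter of $\Omega$, that is, the unique minimizer of $\max_{\omega\in\Omega}d(\cdot,\omega)$ on the Hadamard manifold $\pca$. For small $s>0$, Lemma \ref{contract} gives $d(\phi_sc,\phi_s\omega)\le d(c,\omega)$. Hence $\phi_sc$ is also a minimizer, and so $N(c)=0$.

For any zero $z$ of $N$, Lemma \ref{contract} shows that $d(h(s),z)-Ce^{\epsilon s}$ is non-increasing for a suitable $C$. Therefore $d(h(s),z)$ has a limit as $s\to-\infty$. Taking $z=c$, we see that $d(\cdot,c)$ is constant on $\Omega$.

Now pick $\omega=c(e^A\cdot,\cdot)\in\Omega$. The distance to $c$ is constant along its orbit, so $A$ is a derivation by Lemma \ref{contract}. It is symmetric for $c$, and hence it commutes with $\Ric_c=\unm(W-I)$ by \eqref{comm}. Thus $\omega$ is the pullback of $c$ by an automorphism commuting with $W$, and $N(\omega)=0$. Taking $z=\omega$, the function $d(h(s),\omega)$ has a limit, which must be zero.
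\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $X_1,\dots,X_n$ be a local frame of $TM=\ngo$ with $WX_i=w_iX_i$, and write $[X_i,X_j]=\sum c_{ij}^kX_k$. The filtration is Lie if and only if, in all such frames, $c_{ij}^k\equiv0$ whenever $w_k>w_i+w_j$. The symbol is then obtained by keeping the $c_{ij}^k$ with $w_k=w_i+w_j$.

In the rescaled frame $E_i=t^{w_i/2}X_i$, the metric $t^{-1}g(t)$ has components $\hg_{ij}=\hg(X_i,X_j)$, and the structure functions are
$$
c(t)_{ij}^k=t^{(w_i+w_j-w_k)/2}\,c_{ij}^k .
$$
By the Appendix,
\begin{equation}\label{frame}
\Rc(g)(E_i,E_j)=\Rc(\hg,c(t))_{ij}+\mathcal{D}_{ij}.
\end{equation}
Here the first term is algebraic and quadratic in $c(t)$. The second is a sum of contractions, by means of $\hg^{\pm1}$, of $EE\hg$, $E\hg\otimes E\hg$, $c(t)\otimes E\hg$ and $Ec(t)$, where $E$ denotes differentiation along one of the $E_i$.

\subsection{Proof of part (i)}
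Let $g(t)$ be an adapted Ricci flow, and suppose that $F$ is not Lie. In some frame, the maximum $m$ of $w_k-w_i-w_j$ over all $c_{ij}^k\not\equiv0$ is positive. Choose a point $x$ where one of the maximal coefficients does not vanish. At $x$ we have $t^{m/2}c(t)\to\nu\ne0$ and $\mathcal D=O(t^{-m/2})$.

The maps $\nu(X,\cdot)$ strictly raise weights, so they and their squares are traceless. It follows from \eqref{frame} and \eqref{scal} that
$$
t\,\scal(g(t))(x)=t^{-m}\big(-\unc|\nu|^2_{\hg(t)}+o(1)\big)\longrightarrow-\infty .
$$
But every Ricci flow defined for $t\in(0,T]$ on a closed manifold satisfies $\scal\geq-\frac n{2t}$, by the maximum principle. This contradiction shows that $F$ is a Lie filtration.

For a Lie filtration, $c(t)$ equals $\mu$ plus terms with positive powers of $t$, and each derivative $E$ carries a positive power of $t$. Now $\hg_{ij}=t^{-1+(w_i+w_j)/2}g(X_i,X_j)$. By \eqref{frame}, the Ricci flow equation is therefore equivalent to
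\begin{equation}\label{eq}
t\,\partial_t\hg=N(\hg)+\sum_{\lambda}t^\lambda P_\lambda(\hg).
\end{equation}
Here $N$ is given at each point $x$ by \eqref{N} for the bracket $\mu_x$. The sum is finite, and each $\lambda$ is a positive number in the group generated by the $w_i/2$. Each $P_\lambda$ is a differential operator of order at most two, polynomial in $\hg^{\pm1}$ and the derivatives of $\hg$, with smooth coefficients. The $P_\lambda$ are globally defined, because the whole right hand side is, and distinct powers of $t$ are linearly independent. We fix $\epsilon>0$ not larger than any $\lambda$.

For an adapted flow, the sum in \eqref{eq} is $O(t^\epsilon)$. Lemma \ref{back}, with $s=\log t$, shows that $\hg(t)$ converges at each point $x$ to a zero $\gamma_x$ of $N$. Since $\hg(t)$ is bounded in every $C^k$, the limit is smooth and the convergence is in $C^\infty$. By Lemma \ref{zeros}, $(F,\gamma)$ is a nilsoliton datum. \qed

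\subsection{Two properties of adapted metrics}
Let $g(t)$ be any family adapted to a Lie filtration. The components in the frame $E_i$ of the covariant derivatives of the curvature of $t^{-1}g(t)$ are universal polynomials in $\hg^{\pm1}$, $c(t)$ and their $E$-derivatives. These are bounded, so
\begin{equation}\label{curv}
|\nabla^k\Rm|_{g(t)}\le C_k\,t^{-1-k/2},\qquad k\geq0 .
\end{equation}

We call a time-dependent tensor {\it negligible} if its $C^k(M)$ norm is $O(t^m)$ as $t\to0$, for all $k$ and $m$. Each $C^k$ norm of $g(t)^{\pm1}$ is bounded by a power of $t^{-1}$. Hence this property can equally be tested with the norm and the covariant derivative of $g(t)$.

\subsection{Proof of part (ii)}
Let $(F,\gamma)$ be a nilsoliton datum.

{\it Step 1: an approximate solution.} By Lemma \ref{zeros}, there is an integer $\ell$ such that all the $w_i/2$ lie in $\frac1\ell\mathbb Z$. With $\tau=t^{1/\ell}$, equation \eqref{eq} involves only integer powers of $\tau$, and $t\partial_t=\frac1\ell\tau\partial_\tau$.

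Substitute a formal series $\gamma+\sum_{j\geq1}\tau^j\gamma_j$. The equation holds to order zero because $N(\gamma)=0$. The coefficient of $\tau^j$ gives
$$
\big(\tfrac j\ell-L\big)\gamma_j=R_j,
$$
where $R_j$ is a smooth tensor determined by $\gamma,\gamma_1,\dots,\gamma_{j-1}$, and $L$ is the fibrewise linearization of $N$ at $\gamma$. By Lemma \ref{linear}, $\frac j\ell-L$ is an invertible smooth bundle map, even where the rank of $L$ jumps. So all the $\gamma_j$ exist and are smooth.

By Borel's lemma there is a tensor, smooth in $(\tau,x)$ up to $\tau=0$, with this Taylor series. It is positive definite for small $\tau$. Let $\bg(t)$ be the metrics which correspond to it under \eqref{hat}. They are adapted, and
$$
Z:=\partial_t\bg+2\Rc(\bg)
$$
is negligible. In particular, the bounds \eqref{curv} hold both for $\Rm(\bg)$ and for $\partial_t\bg$.

{\it Step 2: the Ricci--DeTurck flow.} In this step, norms, $\nabla$ and $\Rm$ refer to $\bg(t)$. Consider the strictly parabolic equation
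\begin{equation}\label{DT}
\partial_t\tg=-2\Rc(\tg)+\mathcal L_V\tg,\qquad V^k=\tg^{ij}\big(\Gamma(\tg)_{ij}^k-\Gamma(\bg)_{ij}^k\big),
\end{equation}
with initial condition $\tg(t_0)=\bg(t_0)$ at some $t_0>0$. Put $h=\tg-\bg$ and $\square=\partial_t-\tg^{ab}\nabla_a\nabla_b$. By the formula for the right hand side of \eqref{DT} in \cite[Lemma 2.1]{Shi}, as long as $|h|\le\frac12$ we have
\begin{equation}\label{h}
\square h=\Rm*\,h+\nabla h*\nabla h-Z .
\end{equation}
Here and below, $*$ denotes a contraction whose coefficients are universal smooth functions of $h$. Define
$$
Q_k=\sum_{i=0}^kt^i|\nabla^ih|^2,\qquad z_k(t)=\sum_{i=0}^kt^{i+1}\sup_M|\nabla^iZ|^2 .
$$

Let $k\geq2$. Assume that $Q_2\le\frac14$ and, if $k\geq3$, that $Q_{k-1}\le B$. We claim that
\begin{equation}\label{Q}
\square Q_k\le\frac Kt\,Q_k+z_k(t),
\end{equation}
where $K$ depends only on $k$, $B$ and $\bg$.

To see this, differentiate \eqref{h} and commute derivatives. For $i\le k$, the tensor $\square\nabla^ih+\nabla^iZ$ is a sum of terms of two types:
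\begin{itemize}
\item $\nabla^{j_1}h*\dots*\nabla^{j_p}h$, with $p\geq2$, all $j_\alpha\geq1$ and $\sum j_\alpha=i+2$;
\item $\nabla^lY*\nabla^{j_1}h*\dots*\nabla^{j_p}h$, with $p\geq1$, $l+\sum j_\alpha=i$, and $Y$ equal to $\Rm$ or $\partial_t\bg$.
\end{itemize}
A factor $\nabla^{i+1}h$ occurs only in $\nabla h*\nabla^{i+1}h$. In every other term all the orders $j_\alpha$ are at most $k$, and for $k\geq3$ at most one of them equals $k$. Our assumptions and \eqref{curv} therefore give
$$
|\square\nabla^ih|\le C\big(t^{-1/2}|\nabla^{i+1}h|+t^{-1-i/2}Q_k^{1/2}\big)+|\nabla^iZ| .
$$
Since $\tg^{-1}\geq\frac23\bg^{-1}$ and $|\partial_t\bg|\le C/t$, we also have
$$
\square|\nabla^ih|^2\le2|\nabla^ih|\,|\square\nabla^ih|-\tfrac43|\nabla^{i+1}h|^2+\tfrac Ct|\nabla^ih|^2 .
$$
Multiplying by $t^i$, summing and applying Young's inequality proves \eqref{Q}.

As $Q_k(t_0)=0$, the maximum principle now gives
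\begin{equation}\label{Qbound}
\sup_MQ_k(t)\le t^K\int_0^ts^{-K}z_k(s)\,ds .
\end{equation}
The right hand side is $O(t^m)$ for every $m$, and it does not depend on $t_0$. Choose $T$ so small that for $k=2$ it is at most $\frac18$ on $(0,T]$, and take $t_0<T$. By continuity, the assumption $Q_2\le\frac14$ holds for as long as the solution exists in $[t_0,T]$. By induction, \eqref{Qbound} then holds for all $k$, with constants independent of $t_0$.

Thus the solution stays bounded in every $C^k$ and extends to $[t_0,T]$. Letting $t_0\to0$ along a subsequence, we obtain a solution $\tg$ of \eqref{DT} on $(0,T]$ with $\tg-\bg$ negligible.

{\it Step 3: removing the gauge.} The vector field $V$ is negligible. So there are diffeomorphisms $\psi_t$ with $\partial_t\psi_t=-V\circ\psi_t$ and $\psi_0=\mathrm{id}$, and they differ from the identity by $O(t^m)$ in $C^k$ for all $k,m$. Then $g=\psi_t^*\tg$ is a Ricci flow, and
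$$
g-\bg=\psi_t^*(\tg-\bg)+(\psi_t^*\bg-\bg)
$$
is negligible. Hence $\hg(t)\to\gamma$ in $C^\infty$.

Finally, let $u$ be the difference of the rescalings \eqref{hat} of $g$ and $\bg$. Both rescalings solve \eqref{eq} up to an error which vanishes to infinite order at $\tau=0$. Subtracting the two equations and differentiating repeatedly, we see that all $\tau$-derivatives of $u$ are negligible. So $\hg$ is smooth in $(\tau,x)$ up to $\tau=0$. \qed

\subsection{Proof of part (iii)}
Let $g_1,g_2$ be adapted Ricci flows on $(0,T]$ with the same limit, and put $u=\hg_2-\hg_1$. We first show that $u$ is negligible.

Suppose that $\|u\|_{C^k}=O(t^\alpha)$ for all $k$, which is true for $\alpha=0$. With $f_i=\sum t^\lambda P_\lambda(\hg_i)$, we have
$$
|\hg_2^{-1}f_2-\hg_1^{-1}f_1|\le Ct^\epsilon\|u\|_{C^2}=O(t^{\alpha+\epsilon}).
$$
Apply Lemma \ref{contract} at each point, with $s=\log t$, and let $s_1\to-\infty$. Since the two limits agree, we get $\|u\|_{C^0}=O(t^{\alpha+\epsilon})$. The interpolation inequality $\|u\|_{C^k}^2\le C\|u\|_{C^0}\|u\|_{C^{2k}}$ then gives $\|u\|_{C^k}=O(t^{\alpha+\epsilon/2})$ for all $k$. By iteration, $u$ is negligible.

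Consequently, the differences $h$, $A$ and $S$ of the metrics, the Levi-Civita connections and the $(3,1)$ curvature tensors of $g_1$ and $g_2$ are negligible. The two metrics are uniformly equivalent and satisfy \eqref{curv}. Inserting these bounds in the evolution inequalities of \cite[Section 1.1]{Kts}, we obtain, with respect to $g_1$,
\begin{gather*}
|\partial_th|\le C|S|,\qquad |\partial_tA|\le C\big(t^{-3/2}|h|+t^{-1}|A|+|\nabla S|\big),\\
|\partial_tS-\Delta S-\operatorname{div}U|\le C\big(t^{-2}|h|+t^{-3/2}|A|+t^{-1}|S|\big),
\end{gather*}
for a tensor $U$ with $|U|\le C(t^{-3/2}|h|+t^{-1}|A|)$. Consider the energy
$$
\eca(t)=\int_M\big(t^{-2}|h|^2+t^{-1}|A|^2+|S|^2\big)\,d\mathrm{vol}_{g_1(t)} .
$$
When we differentiate, the variation of the norms and of the volume contributes at most $C\eca/t$. Integration by parts produces the term $-2\int|\nabla S|^2$, which absorbs the gradients in $|U||\nabla S|$ and $t^{-1}|A||\nabla S|$. All the remaining terms are bounded by $C\eca/t$.

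Hence $\eca'\le K\eca/t$ for some $K$, so $t^{-K}\eca$ is non-increasing. It tends to $0$ as $t\to0$, because $h$, $A$ and $S$ are negligible. Therefore $\eca\equiv0$ and $g_1=g_2$. \qed

\section{Ricci flow and sub-Riemannian geometry}\label{appl}

We now describe the geometry of these solutions near $t=0$. Let $N_x$ denote the simply connected Lie group of the symbol at $x$, with the left-invariant metric defined by $\gamma_x$.

\begin{proposition}\label{geom}
Let $g(t)$ be the Ricci flow of a nilsoliton datum $(F,\gamma)$.
\begin{enumerate}
\item[(i)] If $t_j\to0$ and $x_j\to x$, then $(M,t_j^{-1}g(t_j),x_j)$ converges to $N_x$ in the smooth pointed sense. For small $t$, we have $|\Rm|\le C/t$ and $\inj\geq c\sqrt t$.
\item[(ii)] If $F_1\neq TM$ is bracket generating, then $a_1<1$, and the distance of $t^{a_1-1}g(t)$ converges uniformly to the Carnot--Carath\'eodory distance of $(F_1,\gamma|_{F_1})$.
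\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take a frame $X_i$ near $x$ as in Section \ref{proof}. For $v\in\RR^n$, let $\Phi_j(v)$ be the image of $x_j$ under the time-one flow of $\sum v_it_j^{w_i/2}X_i$. This map is a system of canonical coordinates at $x_j$ composed with the contraction $t_j^{W/2}$. So it is an embedding on any given ball for large $j$, and $c(t_j)\circ\Phi_j\to\mu_x$ and $\hg(t_j)\circ\Phi_j\to\gamma_x$ smoothly on compact sets.

By the structure equations, the pullback under $\Phi_j$ of the coframe dual to $\{E_i\}$ solves a linear ODE along rays, with coefficients given by $c(t_j)\circ\Phi_j$. It therefore converges smoothly to the solution for the constant coefficients $\mu_x$. That solution is the left-invariant coframe of $N_x$ in exponential coordinates, which proves the convergence.

The curvature bound is \eqref{curv}. By compactness of $M$, the convergence gives a uniform lower bound for the volumes of the unit balls of $t^{-1}g(t)$. The injectivity radius bound then follows from \cite{CGT}.

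(ii) The symbols are not abelian, since $W\ne I$. By \eqref{ricci} they have negative scalar curvature, so $a_1<1$ by \eqref{sol}. The metric $t^{a_1-1}g(t)$ is $(1+o(1))$-bi-Lipschitz to $\gamma(t^{a_1I-W}\cdot,\cdot)$, so it suffices to consider the distances $d_t$ of the latter metrics.

These metrics equal $\gamma$ on $F_1$, and they increase to $+\infty$ off $F_1$ as $t\downarrow0$. Hence the $d_t$ increase and satisfy $d_t\le d_{cc}$. Minimizing $d_t$-geodesics between two fixed points, parametrized on $[0,1]$, are bounded in $W^{1,2}$, and their components transverse to $F_1$ tend to zero in $L^2$. They subconverge to a horizontal curve of length at most $\lim d_t$. Thus $d_t\to d_{cc}$ pointwise. Since $d_{cc}$ is continuous (see \cite[Chapter 2]{Mnt}), the convergence is uniform by Dini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subR}]
Extend $\gamma_1$ to a nilsoliton datum with $F_1=D$, using Proposition \ref{two} in case (a) and Example \ref{rank2} in case (b). Then apply Theorem \ref{main}(ii) and Proposition \ref{geom}.
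\end{proof}

\begin{remark}\label{rem}
By Theorem \ref{main}(i) and Proposition \ref{two}, if a Ricci flow is adapted to a step two filtration $D\subset TM$, then the limit metric on $D$ is balanced. Thus, on a contact manifold of dimension at least $5$, only the metrics compatible with the contact structure occur, and each of them determines its flow.

In Example \ref{rank2} with $n\geq4$, by contrast, the hyperplane field $E$ and the metric on $E/D$ are free. Different choices give different Ricci flows with the same limit $d_{cc}$. A $(2,3,5)$ structure is even the limit of flows modelled on non-isomorphic nilsolitons. Example \ref{rank2} gives diameter of order $t^{1/6}$, and Example \ref{235} gives diameter of order $t^{7/24}$.
\end{remark}

In Theorem \ref{subR} the diameter of $g(t)$ is of order $t^{(1-a)/2}$, so it tends to zero. Every closed almost contact manifold admits a contact structure \cite{BEM}, and every closed parallelizable $4$-manifold admits an Engel structure \cite{Vgl}. These fall under cases (a) and (b) respectively, and we obtain the following.

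\begin{corollary}
Let $M$ be a closed almost contact manifold of dimension at least $3$, or a closed parallelizable $4$-manifold. Then $M$ carries a Ricci flow $g(t)$, $t\in(0,T]$, such that
$$
|\Rm|\le C/t,\qquad \inj\geq c\sqrt t,\qquad \lim_{t\to0}\diam(M,g(t))=0 .
$$
\end{corollary}

This applies for instance to the spheres and tori of every odd dimension $n\geq3$.

\begin{remark}
By Theorem \ref{main}(iii), any diffeomorphism which preserves a nilsoliton datum is an isometry of $g(t)$ for all $t$. So the theorem attaches a canonical curve of Riemannian metrics to each balanced step two structure, and to each $(2,3,5)$ structure with a metric. The recursion in Step 1 of the proof of part (ii) computes its whole expansion at $t=0$ from local data.
\end{remark}

\section{Appendix: Ricci curvature in a moving frame}

Let $h$ be a metric and $E_1,\dots,E_n$ any local frame. Write $h_{ij}=h(E_i,E_j)$ and $[E_i,E_j]=\sum\nu_{ij}^kE_k$, and put $\nu_{ijk}=\sum\nu_{ij}^lh_{lk}$. Koszul's formula reads
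$$
h(\nabla_{E_i}E_j,E_k)=\Lambda_{ijk}+\unm\big(E_ih_{jk}+E_jh_{ik}-E_kh_{ij}\big),
$$
where $\Lambda_{ijk}=\unm(\nu_{ijk}-\nu_{jki}+\nu_{kij})$. Define $\Lambda_X$ by $h(\Lambda_{E_i}E_j,E_k)=\Lambda_{ijk}$. In the resulting expression for the Ricci tensor, the terms which contain no derivative of $h_{ij}$ or $\nu_{ij}^k$ add up to
$$
\Rc(h,\nu)(Y,Y')=\tr\big(X\mapsto[\Lambda_X,\Lambda_Y]Y'-\Lambda_{\nu(X,Y)}Y'\big).
$$
The other terms are contractions of $EEh$, $Eh\otimes Eh$, $\nu\otimes Eh$ and $E\nu$. This proves \eqref{frame}. When $\nu$ is a Lie bracket, $\Rc(h,\nu)$ is the Ricci tensor of the corresponding left-invariant metric.

We also need its trace for a skew-symmetric $\nu$ which may fail the Jacobi identity. Work in an orthonormal basis $\{e_i\}$, and put
$$
P=\sum\nu_{ijk}^2=|\nu|^2,\qquad Q=\sum\nu_{ijk}\nu_{jki}=-\sum\tr\big((\ad e_i)^2\big),
$$
where $\ad X=\nu(X,\cdot)$. Then
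$$
\tr_h\Rc(h,\nu)=-\Big|\sum\Lambda_{e_j}e_j\Big|^2+\sum\Lambda_{ijk}\Lambda_{jik}-\sum\nu_{ijk}\Lambda_{kji}.
$$
The $k$-th component of $\sum\Lambda_{e_j}e_j$ is $\tr\ad e_k$. Expanding $\Lambda$, the last two sums are $\unc P-\unm Q$ and $\unm P-Q$. Therefore
\begin{equation}\label{scal}
\tr_h\Rc(h,\nu)=-\unc|\nu|^2-\unm\sum\tr\big((\ad e_i)^2\big)-\sum(\tr\ad e_i)^2 .
\end{equation}

\end{document}
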